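\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\bP}{{\bf P}}
\newcommand{\bE}{{\bf E}}
\newcommand{\mc}{{\rm mc}}
\newcommand{\cn}[1]{\|#1\|_{\square}}
\newcommand{\done}{\hfill $\square$}

\title{How to Hide a Large Cut from Sublinear Algorithms,\\
and How to Detect a Large Cut Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Semidefinite programming estimates the maximum cut of a graph within the
Goemans--Williamson ratio $0.87856\ldots$. Can one do as well by reading
only $N^{1-\delta}$ edges of a bounded-degree graph on $N$ vertices?
The best known obstacle, dating from 2002, applies to ratios above
$16/17$. We show that the answer is no, for every $\delta>0$ and with
unlimited computing time. The ratio $0.8783$ is unattainable, and one
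cannot even tell a maximum cut of $5/9$ from one arbitrarily near $1/2$.
In contrast, a sparse matrix whose normalized cut norm is any positive
constant can be told, with $N^{1-\delta}$ queries, from one whose cut norm
is near zero. Both proofs truncate a statistic according to an observable
test, so that its variance is bounded without any mixing assumption.
\end{abstract}

\section{Background}

Let $G$ be a graph with $N$ vertices and maximum degree $d$, and write
$\mc(G)$ for the largest fraction of edges crossing a bipartition. An
algorithm has \emph{ratio} $\alpha$ if, with probability at least $2/3$,
its output lies in $[\alpha\,\mc(G),\mc(G)]$. Ratio $1/2$ is trivial.
Semidefinite programming gives ratio $0.87856\ldots$ \cite{GW}. For each
$c>1/2$ it also distinguishes $\mc(G)\ge c$ from $\mc(G)\le 1/2+\eta$, for
some $\eta(c)>0$ \cite{CW}.

Now let the algorithm learn about $G$ only through \emph{queries}, each
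returning one neighbor of a chosen vertex. With $o(\sqrt N)$ queries the
trivial ratio cannot be beaten by a constant independent of $d$
\cite{Y11}, and Chiplunkar et al.\ \cite{CKKMP} pushed the exponent
slightly above $1/2$. Beyond that point random walks become useful. They
test bipartiteness \cite{GR} and beat ratio $1/2$ on expanders and
clusterable graphs \cite{PY,JK}, and Yoshida \cite{Y26} has recently given
a tolerant bipartiteness tester for general graphs. At the other end,
ratios above $16/17$ require $\Omega(N)$ queries \cite{BOT}.

This leaves open whether $N^{1-\delta}$ queries are as powerful as
semidefinite programming. Fei, Minzer and Wang \cite{FMW} discuss the
hierarchy running from sublinear to polynomial-time approximation. Fei and
Rubinfeld \cite{FR} analyze a random walk tester through the
Goemans--Williamson relaxation, and ask whether that connection yields
sublinear approximation on general graphs. (Their Problem 1.11 is the case
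of nearly bipartite graphs, which is not our subject.) Our main result,
Theorem \ref{T1}, shows that both of the semidefinite guarantees above are
out of reach.

The truncation step in Theorem \ref{T2} follows Bandyopadhyay and Aldous \cite{BA}, who wanted
error bars for a Markov chain of unknown mixing time. They start runs from
exact samples, apply a test to each run, and truncate the runs that fail.
The truncated statistic has small variance unconditionally, and $n$ passes
in $n$ trials show that truncation has probability $O(1/n)$. Whether the
test is likely to be passed becomes a separate question. The proof of Theorem
\ref{T1} has a similar shape: the unknown is the strategy of an adaptive algorithm and the
statistic is its likelihood ratio. In Theorem \ref{T2} the statistic counts
collisions of runs of a chain.

\section{Results}

Algorithms may be randomized and adaptive, and only their queries are
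counted. Limits are as $N\to\infty$ with other parameters fixed, and
``w.h.p.'' means with probability $1-o(1)$.

\begin{theorem}
\label{T1}
Fix $\delta>0$, and consider algorithms making $O(N^{1-\delta})$ queries.\\
(a) No such algorithm has ratio $0.8783$ on graphs of maximum degree $175$.\\
(b) For each $\eta>0$ there is a $d$ such that no such algorithm
distinguishes $\mc(G)\ge 5/9$ from $\mc(G)\le 1/2+\eta$ on graphs of
maximum degree $d$.
\end{theorem}

\subsection{Discussion}

Both tasks are solvable in polynomial time, so the theorem cannot come from
the usual route of transferring an NP-hardness reduction. Instead we plant
a cut of fraction $(1+\theta)/2$ in a random $d$-regular graph. The smallest
eigenvalue reveals such a cut once $\theta$ exceeds about $2d^{-1/2}$. We
show that it is invisible to $N^{1-\delta}$ queries as long as
\begin{equation}
(d-1)\theta^4<1. \label{fourth}
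\end{equation}

Here is a heuristic for the fourth power. A ball of $Q=(d-1)^k$ vertices
contains about $Q^2/N$ cycles of length $2k$. The parity of each has bias
$\theta^{2k}$ and so carries information $\theta^{4k}$. The total is
$(Q/N)((d-1)\theta^4)^k$. The difficulty is that an algorithm need not grow
balls. It can concentrate on places where the parities seen so far happen
to agree.

We have not optimized the constant $0.8783$. Also, our bound is
$N^{1-o(1)}$, whereas the bound of \cite{BOT} at $16/17$ is linear.

\subsection{Outline of construction and proof}

Let $L$ be the likelihood ratio, planted against unplanted, of what has been
explored. There are three steps.\\
(i) Attach to the explored graph a test statistic $Z\ge1$, a weighted count
of its even subgraphs. An edge that runs into known territory gets weight
of order $\log N$.\\
(ii) Show that $\bE[L^2/Z]\le 1+o(1)$ for every strategy. The large weights
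pay for adaptivity.\\
(iii) Show that the good event $Z=1+o(1)$ is likely. Truncated to this
event, $L$ is close to $1$ in mean square.

Second moments of likelihood ratios are standard for planted partitions
\cite{MNS}. Step (ii) uses Bonami's two-point inequality \cite{Bon};
hypercontractivity was used, in a different way, for streaming Max-Cut in
\cite{KKS}. Step (iii) uses a norm bound on trees in the manner of Haagerup
\cite{Haa}.

\subsection{A two-sided version}

The picture changes if deviations of either sign count. Let $M$ be a
symmetric $N\times N$ matrix with at most $d$ nonzero entries in each row,
and with $\sum_w|M(v,w)|\le1$ for all $v$. A query returns a row. Put
\[ \cn{M}:=N^{-1}\max_{x\in[-1,1]^N}\|Mx\|_1 . \]
Up to a factor $4$ this is the normalized cut norm, which semidefinite
programming approximates within a constant factor \cite{AN}. It is the bias
of a two-player XOR game when $M$ describes a regular such game.

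\begin{theorem}
\label{T2}
There is an absolute constant $C$ as follows. For $0<\varepsilon<1/2$ and
any $d$, there are $\delta>0$ and an algorithm making $O(N^{1-\delta})$
queries whose output $Y$ satisfies $Y\le\cn{M}$ w.h.p.\ for every $M$, and
\[ \bP\left(Y\ge\exp(-\varepsilon^{-C})\right)\ge 0.99-o(1)
\quad\mbox{ if } \cn{M}\ge\varepsilon . \]
\end{theorem}

So $Y$ is a lower confidence bound that is always valid. The level it
certifies does not depend on $d$, which is what Theorem \ref{T1}(b) forbids
for Max-Cut. We know of no earlier sublinear algorithm for this task. The
running time of ours is exponential. The level
$\exp(-\varepsilon^{-C})$ cannot be raised above $O(\varepsilon^2)$ (see the
end of Section \ref{sec-con}), and we do not close this gap.

\section{Proof of Theorem \ref{T1}}

\subsection{Construction of the two random graphs}
\label{sec-con}

Fix $d\ge3$ and $0<\theta\le3/8$ satisfying (\ref{fourth}), and let $6$
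divide $N$. Give each vertex $d$ \emph{stubs}. Partition the stubs
uniformly at random into \emph{groups} of six. The edges are formed by
choosing, independently in each group, one of its $15$ perfect matchings.

Under $\bP_0$ the matchings are uniform, so the graph is the configuration
model. Under $\bP_1$ the vertices get independent uniform signs $\chi_v$,
independent of the groups, and stubs inherit these signs. With probability
$8\theta/3$ a group chooses uniformly among the matchings with the most
pairs of opposite sign. Otherwise it chooses uniformly among all $15$.

Let $f_\mu(s)$ be $15$ times the probability of matching $\mu$ given stub
signs $s\in\{\pm1\}^6$. It is nonnegative and even in $s$. It has average
$1$ over $\mu$ and, by symmetry, over $s$. Hence
\begin{equation}
f_\mu(s)=\sum_{|B|\ {\rm even}}c_\mu(B)\prod_{i\in B}s_i,\qquad
c_\mu(\emptyset)=1,\quad |c_\mu(B)|\le1, \label{fourier}
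\end{equation}
and $c_\mu(B)$ has average $0$ over $\mu$ when $B\ne\emptyset$. A best
matching leaves a fraction $|\sum s_i|/6$ of its pairs uncut, and this has
mean $5/16$. So by symmetry $c_\mu(B)=-\theta$ when $B$ is a pair of $\mu$.
Chebyshev's inequality shows that under $\bP_1$ the signs $\chi$ cut a
fraction $(1+\theta)/2+o(1)$ of the edges, w.h.p.

Under either law the expected number of loops and repeated edges is $O(1)$.
Erasing them changes cut fractions by $o(1)$ and can be simulated with $d$
queries per vertex. So we work with the multigraph, where a query names a
stub and returns its partner.

Fix a deterministic algorithm making $Q=\lfloor N^{1-\delta}\rfloor$
queries. (Randomized algorithms are mixtures of these, and constant factors
are absorbed by changing $\delta$.) A vertex is \emph{shown} once it has
appeared in a query or an answer. By symmetry we may assume that a query at
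an unshown vertex always uses the lowest-numbered one, which lies in
$\{1,\ldots,2Q\}$.

We keep a \emph{record} containing more than the algorithm is told. When it
queries a stub whose group is unopened, we \emph{open} the group: we record
its five other (\emph{new}) stubs, and then its matching. Under either law,
given the past record, the new stubs are uniform among the remaining
unopened ones. A vertex is \emph{seen} if it lies in $\{1,\ldots,2Q\}$ or
has a stub in an opened group. A group is \emph{fresh} if its new stubs lie
at five distinct unseen vertices, and \emph{closing} otherwise.

Represent each opened group by a star of five edges, from the queried vertex
to the vertices of the new stubs. The stars form a multigraph $\Gamma$ of
degree at most $5d$. In a fresh group, call the edge to the partner of the
queried stub \emph{ordinary}, and call the other four edges, and their new
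endpoints, \emph{ghosts}. Edges of closing groups are called closing. Using
(\ref{fourth}), choose
\[ \theta^2<\omega<\omega'<(d-1)^{-1/2},\qquad
\kappa:=\frac{\theta^2}{\omega},\qquad
q:=\left\lceil\frac{2\log N}{\log(1/\kappa)}\right\rceil,\qquad
K:=\frac{62q}{\kappa}. \]
Ordinary edges get weight $\omega$. All other edges are \emph{heavy} and get
weight $K$. For an edge set $F$, let $w(F)$ be the product of its weights
and $\partial F$ its set of odd-degree vertices. For a vertex set $A$ define
\[ Z_A:=\sum_{F\subseteq\Gamma:\ \partial F=A}w(F),\qquad
L_A:=2^{-N}\sum_\chi\ \prod_{v\in A}\chi_v
\prod_{\rm opened\ groups}f_\mu(\chi). \]
Write $Z$ and $L$ for the final values of $Z_\emptyset$ and $L_\emptyset$.
Then $L$ is the likelihood ratio of the record.

\begin{proposition}
\label{P1}
For large $N$, $\bE_0[L^2/Z]\le2^{1/q}$.
\end{proposition}

\begin{proposition}
\label{P2}
Under both $\bP_0$ and $\bP_1$, $Z\to1$ in probability, uniformly over
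algorithms.
\end{proposition}

\begin{proposition}
\label{P3}
For $d=175$, under $\bP_0$, $\mc(G)<0.56$ w.h.p.
\end{proposition}

These imply the theorem. By Proposition \ref{P2} there are $\eta_N\to0$ such
that the good event ${\cal G}:=\{Z\le1+\eta_N\}$ holds w.h.p.\ under both
laws. By Proposition \ref{P1},
\[ \bE_0[(L-1)^2;{\cal G}]\le(1+\eta_N)2^{1/q}-2\bP_1({\cal G})+1=o(1). \]
Also $\bE_0[|L-1|;{\cal G}^c]\le\bP_0({\cal G}^c)+\bP_1({\cal G}^c)=o(1)$.
So the two laws of the record are at total variation distance $o(1)$.

For (a) take $d=175$ and $\theta=0.2753$, so that $174\,\theta^4<0.9995$.
Under $\bP_1$ we have $\mc(G)\ge0.63765-o(1)$ w.h.p. Since
$0.8783\times0.63765>0.56$, Proposition \ref{P3} shows that ratio $0.8783$
would distinguish the laws.

For (b) we use Friedman's theorem \cite{Fri}, in the form proved in
\cite{Bor}: in the configuration model with fixed $d\ge3$, w.h.p.\ every
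eigenvalue of the adjacency matrix $A_G$ other than the top one has modulus
at most $2\sqrt{d-1}+o(1)$. Take $d=400$ and $\theta=0.2237$, so that
$399\,\theta^4<0.9992$ and $2\sqrt{399}<40$.

Replace each vertex by a clique of size $b$. Replace each edge by a copy of
a fixed bipartite graph on $b+b$ vertices whose matrix $H$ satisfies
$x^THy=(\sum x_i)(\sum y_j)/40+O(b^{3/2})$ for all sign vectors $x,y$. A
random graph of density $1/40$ will do. If a cut has average sign $m_v$ on
clique $v$, then its fraction of cut edges is
\[ \frac12-\frac{m^TA_Gm+40\|m\|_2^2}{880\,N}+O(b^{-1/2})+o(1). \]
Under $\bP_0$ the numerator is nonnegative for all $m$, w.h.p. Under $\bP_1$
the choice $m=\chi$ gives main term $1/2+(89.48-40)/880>5/9$. Take $b$ to be
a large constant. A query to the new graph costs $O(1)$ queries to the old
one, so (b) follows. \done

\medskip
For the remark after Theorem \ref{T2}, take $M=(A_G-A_{G'})/2d$, where $G'$
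is an independent configuration model, $d$ is large and $\theta=d^{-1/4}$.
Then w.h.p.\ $\cn{M}\le2\theta^2+o(1)$ under $\bP_0$, and
$\cn{M}\ge\theta/2-o(1)$ under $\bP_1$.

\subsection{Proof of Proposition \ref{P1}}

The subsets $F$ of a star correspond one-to-one to the even subsets of its
six stubs. Write $c_\mu(F)$ for the corresponding coefficient in
(\ref{fourier}). Opening a group makes the replacements
\[ L_A\leftarrow\sum_Fc_\mu(F)L_{A\triangle\partial F},\qquad
Z_A\leftarrow\sum_Fw(F)Z_{A\triangle\partial F}, \]
where $F$ runs over these $32$ subsets. By induction $L_A=0$ whenever
$Z_A=0$. Put $\rho_A:=L_A^2/Z_A$, with $0/0=0$, and
\[ \Psi:=\sum_A\rho_A^q . \]
Initially $\Psi=1$. We claim that under $\bP_0$, given the past and the five
new stubs, the updated ratio $\rho_A'$ satisfies
\begin{equation}
\bE_0(\rho_A')^q\le\rho_A^q+\kappa^q\sum_{F\ne\emptyset}
\rho_{A\triangle\partial F}^q . \label{step}
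\end{equation}

Suppose the group is fresh. The new vertices were isolated, so the only $F$
that can contribute consists of the edges to the new vertices lying in $A$.
Thus $\rho_A'=c_\mu(F)^2w(F)^{-1}\rho_{A\triangle\partial F}$. The
prefactor is $1$ if $F=\emptyset$, and $\kappa$ if $F$ is the ordinary edge
alone. Otherwise it is at most $1/(\omega K)\le\kappa$. This gives
(\ref{step}).

Suppose the group is closing. The new value of $L_A$ is $L_A+X$, where $X$
has mean zero over the uniform matching and
$|X|\le b:=\sum_{F\ne\emptyset}|L_{A\triangle\partial F}|$. By convexity,
and then $\binom{2q}{2j}\le\binom qj(2q)^j$,
\[ \bE_0(L_A+X)^{2q}\le\frac{(L_A+b)^{2q}+(L_A-b)^{2q}}2
\le(L_A^2+2qb^2)^q . \]
Now $b^2\le31\sum_{F\ne\emptyset}L_{A\triangle\partial F}^2$ and
$62q=\kappa K$. Also $w(F)\ge K$ for $F\ne\emptyset$, whatever the matching.
So
\[ \bE_0(\rho_A')^q\le\left(
\frac{L_A^2+\kappa K\sum_{F\ne\emptyset}L_{A\triangle\partial F}^2}
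{Z_A+K\sum_{F\ne\emptyset}Z_{A\triangle\partial F}}\right)^q . \]
A ratio of sums is at most the largest ratio of corresponding terms, and
(\ref{step}) follows.

Summing over $A$, each opening multiplies $\Psi$ in conditional expectation
by at most $1+31\kappa^q\le1+31N^{-2}$. So at the end $\bE_0\Psi\le2$, and
$\bE_0[L^2/Z]\le(\bE_0\Psi)^{1/q}$ by Jensen's inequality. \done

\subsection{Proof of Proposition \ref{P2}}

We use only the uniformity of the new stubs, so the argument applies to both
laws. Put $h:=\lfloor\delta\log N/(4\log 5d)\rfloor$. A ball of radius $h$
in $\Gamma$ has $O(N^{\delta/4})$ vertices.

\medskip\noindent
{\em Step 1: closing groups do not accumulate.}
When a closing group is opened, look at the earlier closing groups within
distance $h$ of its vertices. Define its \emph{depth} as one more than their
largest depth, or $1$ if there are none. Let $m_j$ count the groups of depth
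at least $j$. We show by induction that, for each fixed $j$, w.h.p.\
$m_j\le B_j:=N^{1-j\delta/2}$. For $j=1$ this holds because $m_1\le Q$.

While $m_j\le B_j$, only $O(B_jN^{\delta/4})$ stubs are ever within distance
$h$ of a group of depth at least $j$. A group of greater depth contains one
of these stubs, in one of two ways.
\begin{itemize}
\item It is the queried stub. Each stub opens at most one group, which is
closing with conditional probability $O(Q/N)$.
\item It is a new stub. This has conditional probability
$O(B_jN^{\delta/4}/N)$ at each of at most $Q$ openings.
\end{itemize}
So the expected number of deeper groups opened while $m_j\le B_j$ is
$O(B_jN^{-3\delta/4})$, and Markov's inequality completes the induction.

Hence w.h.p.\ all depths are less than $J:=\lceil3/\delta\rceil$. Steps 2
and 3 are deterministic and apply at any time when this holds.

\medskip\noindent
{\em Step 2: short paths have few heavy edges.}
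We first claim that a connected subgraph with at most $h$ edges, whose
closing edges come from groups of depth at most $j$, uses at most $7^j$
closing groups. Take the latest such group. Later edges of the subgraph
belong to fresh groups, so they can be removed as leaves in reverse order of
arrival. Removing the group's own edges then leaves at most six components.
Their closing groups are earlier and within distance $h$, so have depth at
most $j-1$. The claim follows by induction.

Next let $y$ be a ghost vertex of degree at least two. Let $y'$ be the ghost
matched with $y$ in the group that created them. We claim that $y$ or $y'$
lies on a closing edge. This is clear if $y$ holds a new stub of a later
group. Otherwise $y$ has been queried, and was first shown through its
original stub. Then $y'$ was queried, and hence shown, before $y$ was shown.
So $y'$ was first shown through a new stub of a later group, and that group
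is closing.

Now take a path of length at most $h/3$. Apart from at most two at the ends,
each of its ghost edges can be linked to a closing edge as above by adding
at most two edges. The resulting subgraph uses at most $7^J$ closing groups.
Each accounts for at most $5$ closing edges and $12$ ghost edges. So the
path has fewer than $J':=17\cdot7^J+3$ heavy edges.

\medskip\noindent
{\em Step 3: the total weight of paths.}
Ordinary edges are edges of the actual graph, so they form a forest of
degree at most $d$. Root each tree at a leaf, and let $U$ be the
child-to-parent matrix, so that $\|U\|\le\sqrt{d-1}$. Let
$T(u,v):=(\omega')^{{\rm dist}(u,v)}$, with distance taken in the forest.
Entrywise $T\le\sum_{a,b\ge0}(\omega')^{a+b}U^a(U^T)^b$, and therefore
\[ \|T\|\le\lambda:=(1-\omega'\sqrt{d-1})^{-2}. \]
The adjacency matrix of the heavy edges has norm at most $5d$. By Step 2, a
path with $j$ heavy edges has at least $\lfloor j/J'\rfloor(h/3-J')$
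ordinary edges. There are at most $7Q$ seen vertices. So the total weight
$S$ of paths between seen vertices, including those of length zero, obeys
\begin{equation}
S\le7Q\sum_{j\ge0}\lambda(5d\lambda K)^j
(\omega/\omega')^{\lfloor j/J'\rfloor(h/3-J')}=O(Q\log^{J'}N). \label{S}
\end{equation}
Here we used that $K=O(\log N)$, while $(\omega/\omega')^{h/3}$ is
polynomially small in $N$.

\medskip\noindent
{\em Step 4: the total weight of cycles.}
We count loops and double edges as cycles. Suppose a group is opened at $u$,
and let $s(u)$ be the current weight of paths starting at $u$. A new cycle
uses one or two edges of the new star. So the conditional expected weight of
new cycles is
\[ O\left(\frac{Ks(u)}N+\frac{K^2(S+N)}{N^2}\right). \]
Sum this over the openings, stopping when a group of depth $J$ appears. Path
weights only grow, and each vertex opens at most $d$ groups. So the terms
$s(u)$ add up to at most $d$ times the bound (\ref{S}), and the whole sum is
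$o(1)$. With Step 1, the total weight of cycles is $o(1)$ w.h.p. Every even
subgraph is an edge-disjoint union of cycles, so
$1\le Z\le\prod_{{\rm cycles}\ C}(1+w(C))=1+o(1)$. \done

\subsection{Proof of Proposition \ref{P3}}

We take the first moment of the number of locally optimal cuts, a device
used for large degrees in \cite{GL}. Fix a sign vector with average $\mu$.
The signs at the two ends of the $dN/2$ edges have the law of $dN$
independent signs of mean $\mu$, conditioned on their sum being equal to its
mean. That event has probability at least $1/(dN+1)$. By Hoeffding's
inequality, the probability of cutting a given fraction $p\ge0.56$ is at
most
\begin{equation}
\exp\left(-175N(p-1/2+\mu^2/2)^2+o(N)\right). \label{hoeff}
\end{equation}
Since $175\times0.063^2>\log2$, a union bound disposes of all cases except
$0.56\le p\le0.563$ and $|\mu|\le0.08$.

In those cases the cut stubs form fractions $p_\pm=p/(1\pm\mu)$ of the stubs
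on the two sides, with $0.518\le p_\pm\le0.612$. Given $p$, they are
independent uniform subsets of the two sides. In a maximum cut each vertex
without a loop has at least $88$ cut stubs, and w.h.p.\ at most $\log N$
vertices have loops.

Put $t:=p-0.555$ and $\beta(s):=\bP({\rm Bin}(175,s)\ge88)$. On each side,
compare with marking stubs independently with probability $p_\pm-t$. On a
side with $n$ stubs, the chance of marking exactly $p_\pm n$ is at least
$e^{-nD}/(n+1)$. Here the relative entropy $D$ is at most
$t^2/(2\times0.237)$, so $175D\le370t^2$. Hence the conditional probability
that all but $\log N$ vertices have at least $88$ cut stubs is at most
\[ e^{370t^2N+o(N)}\,\beta(p_+-t)^{(1+\mu)N/2}\,\beta(p_--t)^{(1-\mu)N/2}
\le e^{370t^2N+o(N)}\,\beta(0.555)^N . \]
The last step holds because $\beta$, the distribution function of a
Beta$(88,88)$ variable, is log-concave.

Let $a_k:=\bP({\rm Bin}(175,0.555)=k)$. Then $a_{87}>0.0185$ and
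$a_{k-1}/a_k=89k/(111(176-k))$, which gives
$a_{76}+\cdots+a_{87}>3.85\,a_{87}>0.071$. So $\beta(0.555)<0.929$.
With (\ref{hoeff}), the expected number of such cuts has exponential rate at
most
\[ \log2-175(0.055+t)^2+370t^2+\log0.929 . \]
This decreases on $0.005\le t\le0.008$, and is below $-0.001$ at $t=0.005$.
\done

\section{Proof of Theorem \ref{T2}}

Notation in this section is independent of Section 3. The plan is to test
runs of a chain for excessive collisions. If many runs fail, they locate
small blocks, which we measure and remove. If few fail, truncation is cheap
and a collision estimator works. The split into local pieces and a spread-out
remainder follows Arora, Barak and Steurer \cite{ABS}. Collisions of walks
come from \cite{GR}, and exhaustive search over the labels of a sample from
\cite{GGR}.

\subsection{Construction of the confidence bound}

Put $\zeta:=1/\lceil10/\varepsilon\rceil$, $\rho:=\zeta^{1400}$ and
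$k:=\lceil1600/(\rho\zeta^2)\rceil$. There are $k$ \emph{stages}. A stage
receives a matrix $M$ as in the theorem and an integer $\ell$ of order
$\log N$, and sets
\[ \Delta:=\zeta^{-8\ell},\qquad R:=\Delta^2,\qquad r:=\Delta^{20}. \]
We shall have $\Delta\le N^{1/50}$. Random objects are sampled when first
needed and then stored. Query bounds below hold w.h.p., and the algorithm
outputs $0$ if one is exceeded.

The matrix $P(v,w):=|M(v,w)|$ defines a reversible chain with killing. Write
$P(\gamma)$ for the product of its entries along a path $\gamma$. We test
paths from $u$ to $v$ of two lengths, using independent $\ell$-step walks.
\begin{itemize}
\item A path of length $\ell$ is \emph{flagged} if one of $r$ walks from $u$
ends at $v$.
\item A path of length $2\ell$ is flagged if one of $r$ walks from $u$ and
one of $r$ walks from $v$ end at the same state.
\end{itemize}
The flagging probability $\phi_t(u,v)$ for length $t$ satisfies
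$\sum_v\phi_t(u,v)\le r^2$.

Give each state $R$ \emph{slots}. During the time interval $[0,1]$, copies of
each path $\gamma$ of length $\ell$ or $2\ell$ arrive as a Poisson process of
rate $\Delta RP(\gamma)$. Each such \emph{run} is tested, and picks an
independent uniform slot at each position. A flagged run whose slots are all
vacant is \emph{accepted} and occupies them. Let $W(v)$ be the final fraction
of occupied slots at $v$, and put
\[ H:=\sum_{t\in\{\ell,2\ell\}}\ \sum_{\gamma=(\gamma_0,\ldots,\gamma_t)}
P(\gamma)\,\phi_t(\gamma_0,\gamma_t)\prod_{i=0}^t(1-W(\gamma_i)). \]
The rate of acceptances never increases, and its final value is $\Delta RH$.
At most $RN$ runs are accepted. Hence
\begin{equation}
\bE H\le N/\Delta . \label{H}
\end{equation}
This is our form of the ``$n$ passes in $n$ trials'' bound of \cite{BA}.

\begin{proposition}
\label{P4}
Outside a set of \emph{capped} states of expected size $o(N)$, the accepted
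runs through a state can be listed with $r\Delta^{14}$ queries. Capped states
are recognized within the same cost.
\end{proposition}

Let $W'$ equal $1$ at capped states and $W$ elsewhere.

\begin{proposition}
\label{P5}
There is a random partition of the states into blocks, such that the block
of any state can be found with $\Delta^A$ queries, where
$A=A(\varepsilon,d)$ is an integer, and
\[ \bE\sum_{v,w\ {\rm in\ one\ block}}P(v,w)\ge
\frac\rho{16}\,\bE\sum_vW(v)-o(N). \]
\end{proposition}

\begin{proposition}
\label{P6}
With $N/\Delta$ queries one can compute $Y^*$ such that w.h.p.\ both of the
following hold: $Y^*\le\cn{M}+o(1)$; and if $\cn{M}\ge9\zeta$ and
$\sum_vW'(v)\le\zeta^2N$, then $Y^*\ge\zeta^2$.
\end{proposition}

To deduce the theorem, start from $M_0:=M$. At stage $i$, for $0\le i<k$, let
$B_i$ be the part of $M_i$ lying within blocks, and put $M_{i+1}:=M_i-B_i$.
Compute $Y_i^*$. Also estimate $\cn{B_i}$, which is an average over states of
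a number in $[0,1]$ determined by the state's block. So $\log N$ uniform
samples give error $o(1)$ w.h.p. Let $Y'$ be the largest of these $2k$
estimates, and output
\[ Y:=2^{-k}\left(Y'-\zeta/(4k)\right). \]

Conjugating $M_i$ by independent random signs, one per block, and averaging
gives $B_i$. So $\cn{B_i}\le\cn{M_i}\le2^i\cn{M}$, and $Y\le\cn{M}$ w.h.p.

Now suppose $\cn{M}\ge\varepsilon$. The entries removed over all stages have
total modulus at most $N$. By Propositions \ref{P4} and \ref{P5}, some stage
$i$ has $\bE\sum W'\le\zeta^2N/100+o(N)$. At that stage
$\sum W'\le\zeta^2N$ with probability $0.99-o(1)$. Either some
$\cn{B_j}\ge\zeta/k$, or $\cn{M_i}\ge9\zeta$ and Proposition \ref{P6}
applies. In both cases $Y\ge2^{-k}\zeta/(2k)\ge\exp(-\varepsilon^{-C})$.

Finally take $\ell_{i+1}=4(A+1)\ell_i$ and
$\ell_0=\lfloor\beta\log N\rfloor$, with $\beta>0$ so small that
$\Delta_k\le N^{1/50}$. A query to $M_i$ costs at most
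$\prod_{j<i}\Delta_j^{A+1}\le\Delta_i^{1/2}$ queries to $M$. The total cost
is $O(N\Delta_0^{-1/2})$. \done

\subsection{Proof of Proposition \ref{P4}}

Join two flagged runs if they share a slot. The accepted runs form the greedy
independent set of this graph in a uniformly random order. To decide whether
a run is accepted, recursively examine its earlier neighbors in order of
arrival, stopping at the first accepted one. Yoshida, Yamamoto and Ito
\cite{YYI} proved that, on a graph with $n$ vertices and $m$ edges, the
expected number of calls summed over all starting vertices is at most $n+m$.

A run has at most $2\ell+1\le\Delta$ slots. Except with superpolynomially
small probability, each slot is picked by at most $\Delta^2$ runs. Then
$n\le N\Delta^4$ and degrees are at most $\Delta^3$. If $c(v)$ counts the
calls needed for all runs through $v$, the expectation of $\sum_vc(v)$ on
this event is at most $N\Delta^8$. Declare $v$ capped if $c(v)>\Delta^9$.

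To generate the runs using a given slot, make Poisson$(\Delta)$ proposals for
each length and position, running the chain both ways from that slot. Discard
a proposal if it is killed, uses a previously exposed slot, or uses the given
slot at an earlier position. By symmetry of $P$ this gives the correct Poisson
process. With the same exception as above, each slot needs at most $\Delta^2$
proposals, each costing at most $r\Delta$ queries. At most $R+\Delta^{10}$
slots are exposed for one state. \done

\subsection{Proof of Proposition \ref{P5}}

Let $\nu_z(v)$ be the expected fraction of slots at $v$ occupied by runs
starting at $z$, so that $\sum_z\nu_z(v)=\bE W(v)$. Call a step $v\to w$
\emph{upward} for $z$ if $\nu_z(w)\ge\nu_z(v)$. Let $b_z(v)$ be the
probability of an upward step from $v$, and call $v$ \emph{high} if
$b_z(v)>\rho$.

Consider a path of length $t$ from $z$ with fewer than $t/4$ high positions.
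At least $t/2$ of its steps have neither end high. So it or its reversal makes
at least $t/4$ upward steps from states that are not high. By reversibility,
such paths with a given last state have total probability at most
$2\cdot2^t\rho^{t/4}$.

Call a flagged run \emph{exceptional} if its path is of this kind or if it
picks a slot twice. The expected contribution of exceptional runs to
$\sum W$ is at most
\[ 2\Delta N(2\ell+1)\left(2r^2(2\rho^{1/4})^\ell+(2\ell+1)^2/R\right)=o(N), \]
because $\Delta r^2=\zeta^{-328\ell}$ and $2\rho^{1/4}\le\zeta^{349}$. In any
other accepted run, at least one eighth of the slots are at high states. Thus
\begin{equation}
\sum_{z,v,w}P(v,w)\min(\nu_z(v),\nu_z(w))\ge\sum_{z,v}\nu_z(v)b_z(v)
\ge\frac\rho8\,\bE\sum_vW(v)-o(N). \label{overlap}
\end{equation}

For each $v$ at most $D:=(d+1)^{2\ell}$ states $z$ contribute. Estimate
$\nu_z(v)$ by the average $\hat\nu_z(v)$ over $D^2\Delta^2$ independent copies
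of the whole process, recording $0$ when $v$ is capped. Then
$\sum_z\hat\nu_z(v)\le1$ and $\bE\sum_{z,v}|\hat\nu_z(v)-\nu_z(v)|=o(N)$.

We round with exponential clocks, as in \cite{BNS}. Take independent standard
exponentials $\xi_z$, and put $v$ in the block of the $z$ minimizing
$\xi_z/\hat\nu_z(v)$. If all $\hat\nu_z(v)$ vanish, leave $v$ alone. Two
states $v,w$ both choose $z$ with probability at least
\[ \frac{\min(\hat\nu_z(v),\hat\nu_z(w))}
{\sum_{z'}\max(\hat\nu_{z'}(v),\hat\nu_{z'}(w))}
\ge\frac12\min(\hat\nu_z(v),\hat\nu_z(w)). \]
With (\ref{overlap}) this proves the inequality. The block of $v$ lies within
distance $4\ell$ of $v$, and $D$ is a fixed power of $\Delta$, which gives the
query bound. \done

\subsection{Proof of Proposition \ref{P6}}

Put $K(v,w):=(1-W'(v))M(v,w)(1-W'(w))$. Give a path the weight
$\omega(\gamma):=K(\gamma)/P(\gamma)$, so that
$|\omega(\gamma)|\le\prod_i(1-W(\gamma_i))$.

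Put each state in a set $T$ independently with probability $p:=\Delta/r^2$.
Run $r$ \emph{forward} walks of length $\ell$ from each $u\in T$, and $r$
independent \emph{backward} walks of length $\ell$ from each state $v$. A
forward and a backward walk with the same endpoint form a \emph{collision},
which is a path $\gamma$ of length $2\ell$ from $u$ to $v$. For a vector $y$
define
\[ F_y(v):=\Delta^{-1}\sum_{{\rm collisions}\ \gamma\ {\rm ending\ at}\ v}
\omega(\gamma)\,y(\gamma_0). \]
Given $K$, its mean is $(K^{2\ell}y)(v)$.

The \emph{candidates} are the sign vectors $x={\rm sign}(F_y-\tau)$, for real
$y$ and $\tau$. As $F_y$ is linear in the restriction of $y$ to $T$, there are
at most $(N+1)^{|T|+1}$ of them. Draw $\lceil pN\Delta\rceil$ uniform states.
Let $Y^*$ be the largest, over candidates, of the sample average of
$|(Mx)(v)|$.

W.h.p.\ $|T|\le2pN$. By Hoeffding's inequality and a union bound, every sample
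average is then within $o(1)$ of $\|Mx\|_1/N$, w.h.p. This proves the first
assertion. Each state has at most $\Delta$ collisions in expectation, and $W'$
is needed only along collisions. So the expected number of queries is
$O(pN\Delta\cdot r\Delta^{16})=O(N/\Delta^2)$, and Markov's inequality gives
the cost bound.

\medskip\noindent
{\em Truncation.}
We claim that, for any $y$ determined by $M$ and $K$ with
$\|y\|_2\le\Delta^{1/4}\sqrt N$,
\begin{equation}
\bE\|F_y-K^{2\ell}y\|_1\le7N\Delta^{-1/4}. \label{trunc}
\end{equation}
Let $P_*$ be $P^\ell$ with its entries above $1/r$ set to zero. Call a path of
length $2\ell$ from $u$ to $v$, with midpoint $w$, \emph{light} if
\[ P^\ell(u,w)\le1/r,\qquad P^\ell(w,v)\le1/r,\qquad
\mu_{uv}:=r^2P_*^2(u,v)\le1 . \]
Among $r$ walks from $u$ and $r$ walks from $v$, let $Z_{uv}$ count the
collisions satisfying the first two conditions. Then $\bE Z_{uv}=\mu_{uv}$.
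Sorting pairs of collisions by the walks they share gives
\begin{equation}
\bE Z_{uv}^2\le\mu_{uv}^2+3\mu_{uv}. \label{second}
\end{equation}
So $\mu_{uv}>1$ implies $\phi_{2\ell}(u,v)\ge\bP(Z_{uv}>0)\ge1/4$. Likewise
$P^\ell(u,w)>1/r$ implies $\phi_\ell(u,w)\ge1/2$.

Let $a(u)$ be the sum of $P(\gamma)|\omega(\gamma)|$ over paths from $u$ that
are not light. We have just shown that $\sum_ua(u)\le4H$, and clearly
$a(u)\le1$. The centered contribution of these paths to $F_y$ therefore has
expected $\ell_1$ norm at most $2\sum_u|y(u)|a(u)\le4\|y\|_2\sqrt H$. By
(\ref{H}) this averages to at most $4N\Delta^{-1/4}$.

For the light paths, first condition on the backward walks. The contributions
of different $u$ are then independent. By (\ref{second}), their expected
variances, summed over $u$ and $v$, total at most
$\Delta^{-2}\sum_{u,v}4p\,y(u)^2\mu_{uv}\le4\|y\|_2^2/\Delta$. The conditional
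mean at $v$ is an average of $r$ independent terms, one per backward walk. Each
is bounded by $P^\ell|y|$ evaluated at that walk's endpoint. So the variances
of the conditional means total at most $\|y\|_2^2/r$. By Cauchy--Schwarz the
light paths contribute at most $\sqrt5\,N\Delta^{-1/4}$, which proves
(\ref{trunc}).

\medskip\noindent
{\em A good candidate.}
Choose a sign vector $\chi$ with $\|M\chi\|_1=N\cn{M}$. Let $g$ be its
projection on the eigenspaces of $K$ with eigenvalues of modulus at least
$\zeta$. Then $g=K^{2\ell}y$ for some $y$ with
$\|y\|_2\le\zeta^{-2\ell}\sqrt N=\Delta^{1/4}\sqrt N$. Write a bar for clipping
to $[-1/\zeta,1/\zeta]$. We have $\|K(\chi-g)\|_1\le\zeta N$ and
$\|g-\bar g\|_1\le\zeta\|g\|_2^2\le\zeta N$.

Under the hypotheses of the second assertion, the entries of $M-K$ have total
modulus at most $2\zeta^2N$. Passing from $M\chi$ through $K\chi$, $Kg$ and
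$K\bar g$ to $M\bar g$,
\[ \|M\bar g\|_1\ge(9\zeta-2\zeta^2-\zeta-\zeta-2\zeta)N\ge3\zeta N . \]
By (\ref{trunc}), w.h.p.\ $\|M\bar F_y\|_1\ge2\zeta N$. The average of
${\rm sign}(F_y-\tau)$, over $\tau$ uniform on $[-1/\zeta,1/\zeta]$, is
$\zeta\bar F_y$. By convexity some candidate has $\|Mx\|_1\ge2\zeta^2N$, and so
$Y^*\ge\zeta^2$. \done

\end{document}
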